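\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{ex*}{Example}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mom}{mom}
\DeclareMathOperator{\im}{im}
\def\bP{\mathbb P}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\cC{\mathcal C}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\dbar{\bar\partial}

\title{Zeros of 1-forms and purity of discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

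\begin{document}

\begin{abstract}
We prove that the holomorphic one-forms with zeros on a smooth complex projective variety form a finite union of linear subspaces, which are defined over $\Q$ and constant in families. In particular, a morphism to a simple abelian variety is smooth as soon as some one-form pulls back to a form without zeros. These results follow from a purity theorem: a projective homology fiber bundle between smooth varieties is smooth if it is smooth outside codimension two in the base. The proof counts solutions of a perturbed Cauchy--Riemann equation.
\end{abstract}

\maketitle

\section{Introduction}

The zeros of holomorphic one-forms on a smooth complex projective variety $X$ record how far its Albanese morphism is from being smooth. Kotschick \cite{K} asked whether their presence is a topological matter. His question concerns the last two of the following properties, which we label as in \cite{CKSW}.
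\begin{enumerate}
\item[(1$^{\rm hol}$)] Some morphism from $X$ to a nonzero abelian variety is smooth.
\item[(2$^{\rm hol}$)] Some holomorphic one-form on $X$ vanishes nowhere.
\item[(2$^{\rm top}$)] Some closed real one-form on $X$ vanishes nowhere.
\end{enumerate}
Each property implies the next. The last two are equivalent in dimension at most three \cite{HS}, but in general neither implication can be reversed \cite{SY,invisible,CKSW}. The counterexamples to Kotschick's conjecture come from critical points that leave no trace in the homology of the fibers. Thus the set
\[
W(X)\coloneqq\{\omega\in H^0(X,\Omega^1_X)\mid \omega\text{ has a zero}\}
\]
is not determined by the resonance varieties of $X$, whose linearity comes from Hodge theory \cite[Section 2]{CKSW}. We show that it nevertheless has the same structure. We identify $H^0(X,\Omega^1_X)$ with $H^1(X,\R)$ via $\omega\mapsto[\operatorname{Re}\omega]$.

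\begin{theorem}\label{thm:main}
The set of one-forms with zeros has the following properties.
\begin{enumerate}[(i)]
\item For every smooth projective variety $X$ with Albanese variety $A$, there are abelian subvarieties $B_1,\dots,B_l\subset A$ such that
\[
W(X)=\bigcup_{i=1}^l H^0(A/B_i,\Omega^1_{A/B_i}).
\]
\item In a smooth projective family $\{X_t\}$ over a smooth curve, the subsets $W(X_t)\subset H^1(X_t,\R)$ are invariant under parallel transport. In particular, \textup{(2$^{\rm hol}$)} is a deformation invariant.
\end{enumerate}
\end{theorem}

Item (i) answers the question of Dutta, Hao and Liu \cite{DHL} whether $W(X)$ is linear. Linearity was known for finite Albanese morphisms \cite{DHL}, for good minimal models, and in dimension at most three \cite{DHLW}. The analogous statement for forms whose zero locus has bounded codimension holds in codimension one \cite{DHL} and fails in general \cite{DHLW}. Item (ii) is a part of Kotschick's expectation that survives in all dimensions.

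We also determine for which Albanese varieties the first implication above can be reversed.

\begin{corollary}\label{cor:simple}
Let $A$ be a nonzero abelian variety.
\begin{enumerate}[(i)]
\item If $A$ is simple, a morphism $f\colon X\to A$ from a smooth projective variety is smooth if and only if $f^*\omega$ has no zero for some $\omega\in H^0(A,\Omega^1_A)$.
\item Properties \textup{(1$^{\rm hol}$)} and \textup{(2$^{\rm hol}$)} are equivalent for all $X$ with Albanese variety $A$ if and only if $A$ is isogenous to a power of a simple abelian variety.
\end{enumerate}
\end{corollary}

Item (i) is conjectured in \cite[Conjecture 2.13]{DHLW}, where special cases are proved. Schreieder and Yang \cite{SY} showed that such an $f$ is a $\Z$-homology fiber bundle. This would give smoothness by a conjecture of Fern\'andez de Bobadilla and Koll\'ar \cite{FdBK}, but that conjecture is false \cite{invisible}.

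The proof of Theorem \ref{thm:main} passes through a statement about arbitrary projective morphisms. For a morphism $f\colon X\to S$ of smooth varieties, put
\[
\Lambda_f\coloneqq\{(s,\xi)\in T^*S\mid \xi\circ df_x=0\text{ for some }x\in f^{-1}(s)\}.
\]

\begin{theorem}\label{thm:Lagrangian}
If $f$ is projective, then $\Lambda_f$ has pure dimension $\dim S$. Equivalently, it is a finite union of conormal varieties $T^*_ZS$.
\end{theorem}

\begin{remark}
The conclusion of Theorem \ref{thm:Lagrangian} is stated, for proper morphisms, by Migliorini and Shende \cite[Theorem C]{MS}. The standard argument, recalled in Section \ref{sec:forms}, shows that $\Lambda_f$ is isotropic, and this is what matters for bounding singular supports. We know of no earlier proof that components of smaller dimension are absent. Theorem \ref{thm:main}(i), which follows from their absence in a few lines, is treated as open in \cite{DHL,DHLW}; the Lagrangian property is used in \cite{DHL} for finite morphisms only. The next example shows that no argument local on $X$ can prove it.
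\end{remark}

\begin{ex*}
Let $f\colon\C^3\to\C^2$ be given by $f(t,x,y)=(t,y^2+t^2x)$. Then $\Lambda_f$ is the union of the zero section and a single line in $T_0^*\C^2$. The critical points of $y^2$ disappear under the perturbation $t^2x$.
\end{ex*}

In the projective case such a disappearance is impossible.

\begin{corollary}\label{cor:limit}
Let $\mathcal X$ and $\mathcal S$ be varieties that are smooth and projective over a smooth curve $T$, and let $f\colon\mathcal X\to\mathcal S$ be a morphism over $T$. If one of the morphisms $f_t\colon X_t\to S_t$ is smooth, then all of them are.
\end{corollary}

All these results rest on the following theorem, which says that the conjecture of \cite{FdBK} can fail only along divisors. The \emph{discriminant} $\Disc(f)\subset S$ is the set of critical values of $f$.

\begin{theorem}\label{thm:purity}
Let $f\colon X\to S$ be a projective morphism of smooth varieties such that all the sheaves $R^if_*\F_2$ are locally constant near a point $s\in S$. If $\Disc(f)$ has codimension at least two at $s$, then $f$ is smooth over $s$.
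\end{theorem}

The hypothesis on $R^if_*\F_2$ holds for $\Z$-homology fiber bundles and for homotopy fiber bundles. It cannot be dropped, as the blow-up of a point shows. The hypothesis on the codimension cannot be dropped either, by \cite{invisible}.

\begin{remark}
Here is the idea of the proof. Since $\Disc(f)$ has codimension two, a holomorphic arc through $s$ extends to a small, non-holomorphic sphere that meets $\Disc(f)$ only at $s$. We count, modulo $2$, pseudoholomorphic lifts of this sphere through a given point of $X$. At a point of a smooth fiber the count is $1$. At a critical point it is $0$, provided the direction of the arc is not in the image of $df$. The two counts differ by contributions of rational curves in the fibers, and the homological hypothesis lets us move these contributions into a smooth fiber, where they vanish.

Counting sections over a sphere goes back to Seidel \cite{Seidel}. The fact that sections avoid critical points underlies the Floer-theoretic study of singularities in \cite{McLean,FdBP}. We compactify by quasi-maps, as in \cite{Givental}, and add finitely many parameters to achieve transversality, as in \cite{FO}. Our local models are Drinfeld's models for arc spaces \cite{Drinfeld}. No virtual class or gluing theorem is needed.
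\end{remark}

Section \ref{sec:forms} derives all the other results from Theorem \ref{thm:purity}. Section \ref{sec:models} constructs algebraic charts for the spaces of solutions, and Section \ref{sec:purity} uses them to prove Theorem \ref{thm:purity}. Varieties are defined over $\C$. We do not treat non-projective K\"ahler manifolds.

\section{Conormal varieties and zeros of one-forms}\label{sec:forms}

In this section we assume Theorem \ref{thm:purity}.

Let $f\colon X\to S$ be a projective morphism of smooth varieties and put $m=\dim S$. The set $\Lambda_f$ is the proper image of $\{(x,\xi)\mid\xi\circ df_x=0\}$, so it is closed. The tautological one-form of $T^*S$ pulls back to zero on the latter set. By generic smoothness, it vanishes on the smooth locus of each irreducible component of $\Lambda_f$. Hence such a component lies in $T^*_ZS$, where $Z$ is its image in $S$. It has dimension at most $m$, with equality if and only if it equals $T_Z^*S$.

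\begin{proof}[Proof of Theorem \ref{thm:Lagrangian}]
The statement is local on $S$, so after compactifying and resolving we may assume that $X$ and $S$ are projective. Let $\Lambda_1,\dots,\Lambda_l$ be the components of $\Lambda_f$, and suppose that $\dim\Lambda_1<m$.

Choose a line bundle $L$ on $S$ whose sections separate $1$-jets at any two distinct points. The cones $\Lambda_i$ define subvarieties $\widehat\Lambda_i\subset\Omega^1_S\otimes L$ of the total space of the bundle $J^1L$ of $1$-jets, which has dimension $2m+1$. Put $\widehat\Lambda=\bigcup\widehat\Lambda_i$. Let $Z_i\subset H^0(S,L)$ be the closed set of sections whose jet at some point lies in $\widehat\Lambda_i$. Its codimension is at least $m+1-\dim\Lambda_i$. In particular, $Z_1$ has codimension at least two.

Pick a jet in $\widehat\Lambda_1$ that lies in no other $\widehat\Lambda_i$, and let $s$ be its base point. By the same dimension count, a general section $\sigma$ with this jet at $s$ has no jet in $\widehat\Lambda$ at any other point. Thus $\sigma\notin Z_i$ for $i\ne1$. For general sections $\sigma',\sigma''$, we have $\sigma'(s)\neq0$ and the plane $\{\sigma+a\sigma'+b\sigma''\}$ meets $Z_1$ in a finite set. Consider the projection
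\[
\pi\colon Y\coloneqq\{(x,a,b)\mid(\sigma+a\sigma'+b\sigma'')(f(x))=0\}\longrightarrow\C^2 .
\]
The derivative of the equation of $Y$ with respect to $x$ vanishes exactly where the jet of $\sigma+a\sigma'+b\sigma''$ at $f(x)$ lies in $\widehat\Lambda$. Over a Zariski neighborhood $U$ of the origin, this happens only at points $(x,0,0)$ with $f(x)=s$, and it does happen at one such point. At these points the derivative with respect to $a$ is nonzero. Therefore $\pi^{-1}(U)$ is smooth, the function $b$ is a submersion on it, and the origin is the only critical value of $\pi$ in $U$.

Let $\Sigma=\Delta\times\Delta'\subset U$ be a closed bidisc centered at the origin. The function $b$ is also a submersion on $\pi^{-1}(\partial\Delta\times\Delta')$. By Ehresmann's lemma, $\pi^{-1}(\Sigma)$ is a trivial bundle over $\Delta'$. For $b\neq0$, its fiber is a trivial bundle over $\Delta$. It follows that the inclusion of a fiber of $\pi$ into $\pi^{-1}(\Sigma)$ is a homotopy equivalence, first over the points with $b\ne0$ and then over all of the connected set $\Sigma\setminus\{0\}$. The same holds for every smaller bidisc. Passing to the limit, we see that
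\[
H^*(\pi^{-1}(\Sigma),\F_2)\longrightarrow H^*(\pi^{-1}(0),\F_2)
\]
is an isomorphism as well. So the sheaves $R^i\pi_*\F_2$ are constant on $\Sigma$. This contradicts Theorem~\ref{thm:purity}, applied to a connected component of $\pi^{-1}(U)$ containing a critical point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) and Corollary \ref{cor:simple}]
Let $f\colon X\to A$ be a morphism to an abelian variety. The forms $\omega$ for which $f^*\omega$ has a zero are the image of $\Lambda_f$ under the projection $T^*A\to H^0(A,\Omega^1_A)$. The image of a conormal variety $T_Z^*A$ is $H^0(A/B,\Omega^1_{A/B})$, where $B$ is the largest abelian subvariety whose translations preserve $Z$; see \cite[Proposition 3.2]{DHL}. Thus Theorem \ref{thm:Lagrangian} gives Theorem \ref{thm:main}(i). If $A$ is simple, the image of $\Lambda_f$ is either zero or everything, and it is zero exactly when $f$ is smooth. This proves Corollary \ref{cor:simple}(i).

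Now let $A$ be the Albanese variety of $X$, and assume that it is isogenous to a power of a simple abelian variety $A_0$. If (2$^{\rm hol}$) holds, then every $B_i$ in Theorem \ref{thm:main}(i) is nonzero. The homomorphisms that kill $B_i$ span a proper subspace of $\Hom(A,A_0)\otimes\Q$, so some $\varphi\colon A\to A_0$ kills none of the $B_i$. Then $\varphi(B_i)=A_0$ for all $i$. Hence no nonzero form pulled back from $A_0$ lies in $W(X)$, and $X\to A_0$ is smooth.

For the converse we use the example of \cite{SY}. If $A$ is not isogenous to such a power, write $A=A_1+A_2$ with nonzero abelian subvarieties that have no common simple factor. Blow up $A\times\bP^1$ along $A_1\times\{0\}$ and $A_2\times\{\infty\}$. A one-form has a zero on the blow-up if and only if it restricts to zero on $A_1$ or on $A_2$. So (2$^{\rm hol}$) holds. Every homomorphism from $A$ to a simple abelian variety kills $A_1$ or $A_2$, so (1$^{\rm hol}$) fails.
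\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
The set $\Lambda_{f_t}$ is the image of $\Lambda_f|_{S_t}$ under restriction of covectors to $S_t$. Since $\mathcal X\to T$ is smooth, $\Lambda_f$ contains no nonzero covector pulled back from $T$. Therefore, for each component $T^*_Z\mathcal S$ of $\Lambda_f$, the subvariety $Z$ is not contained in a fiber, and so it maps onto $T$.

If some $f_t$ is not smooth, there is such a component with $Z\neq\mathcal S$. It contains a nonzero covector over each point of $Z$, and this covector restricts nontrivially to the fiber. Hence no $f_t$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
After a finite base change, the family $\mathcal X\to T$ has a section and hence a relative Albanese morphism $a\colon\mathcal X\to\mathcal A$. The sets $W(X_t)$ form a closed algebraic subset of the Hodge bundle, which is the image of $\Lambda_a$. By the previous proof, every component of $\Lambda_a$ dominates $T$.

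Over a disc $\Delta\subset T$, identify all the groups $H^1(X_t,\R)$ with a fixed space $H$. For a rational subspace $H'\subset H$, let $\Delta(H')$ be the set of $t\in\Delta$ for which $H'$ is a sub-Hodge structure contained in $W(X_t)$. Being a sub-Hodge structure is an analytic condition on $t$. If it holds for all $t$, then $H'$ defines a holomorphic subbundle of the Hodge bundle, and containment in $W(X_t)$ is again an analytic condition. So $\Delta(H')$ is either countable or all of $\Delta$.

Let $W$ be the union of those $H'$ with $\Delta(H')=\Delta$. Then $W\subset W(X_t)$ for all $t$. By item (i), equality holds outside a countable subset of $\Delta$; in particular $W$ is closed. The points of $\Lambda_a$ over the complement of this countable set are dense in $\Lambda_a|_\Delta$. Hence $W(X_t)=W$ for all $t\in\Delta$.
\end{proof}

\section{Finite-dimensional models for bubbling}\label{sec:models}

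From now on, $X\subset\bP^N\times\C^r$ is a smooth closed subvariety of dimension $n$ with projection $p\colon X\to\C^r$. Let $\omega_{FS}$ be the pullback to $X$ of the Fubini--Study form, normalized so that a line has area one. Let $J_kX$ be the variety of $k$-jets of holomorphic germs $(\C,0)\to X$. We fix an integer $D\geq0$.

\subsection{Ideal solutions}

An \emph{equation} consists of an open set $\Theta\subset\R^L$ and antilinear maps $\nu_\theta(z,x)\colon T_z\bP^1\to T_xX$, depending smoothly on $(\theta,z,x)\in\Theta\times\bP^1\times X$. An \emph{ideal solution} is a triple $(\theta,u,E)$, where $E$ is an effective divisor on $\bP^1$ and $u\colon\bP^1\to X$ is a smooth map with
\begin{equation}\label{eq:CR}
\dbar u=\nu_\theta(z,u).
\end{equation}
To it we attach the signed measure $\mu=u^*\omega_{FS}+E$ on $\bP^1$, whose total mass is an integer. With $dA$ a fixed area form and suitable norms,
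\begin{equation}\label{eq:lower}
\mu\geq-|\nu_\theta(z,u)|^2\,dA.
\end{equation}

A sequence of ideal solutions \emph{converges} to $(\theta,u,E)$ if $\theta_i\to\theta$, $p\circ u_i\to p\circ u$ uniformly, $u_i\to u$ in measure, and $\mu_i\to\mu$ weakly. By \eqref{eq:lower}, this topology comes from a metric, using the Sobolev $H^{-2}$-norm for the measures.

\begin{lemma}\label{lem:compact}
A sequence of ideal solutions has a convergent subsequence if $\theta_i$ converges in $\Theta$ and the maps $p\circ u_i$ and the total masses of $\mu_i$ are bounded.

If $(\theta_i,u_i,E_i)\to(\theta,u,E)$ and $E_i\to E'$, then $E'\leq E$, and $u_i\to u$ in $C^\infty$ on compact subsets of $\bP^1\setminus\supp(E-E')$.
\end{lemma}

\begin{proof}
By \eqref{eq:lower}, the degrees of the $E_i$ are bounded, so we may assume $E_i\to E'$. The graphs of the $u_i$ lie in a compact subset of $\bP^1\times X$. They are pseudoholomorphic for a convergent sequence of almost complex structures, tamed there by a product K\"ahler form, and they have bounded area. Gromov compactness \cite[\S4.6 and \S5.3]{McS} gives a subsequence that converges smoothly to a solution $u$ away from finitely many points. At each of these points, $u_i^*\omega_{FS}$ concentrates a mass equal to the degree of a nonconstant tree of rational curves in $X$. This is a positive integer, as $p$ contracts such curves. Adding these masses to $E'$ defines $E$. Finally, $p\circ u_i$ and $\dbar(p\circ u_i)$ are bounded, so the maps $p\circ u_i$ are equicontinuous.

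The second assertion follows by applying this argument to subsequences.
\end{proof}

In particular, $\deg E$ and the multiplicity of $E$ at $0$ are upper semicontinuous.

Put $P=\supp E\cup\{0\}$. We call an ideal solution \emph{tame} if $\nu_{\theta'}(z,\cdot)=0$ for all $(\theta',z)$ near $\{\theta\}\times P$. This is an open condition. For a tame solution, $u$ is holomorphic near $P$, and the linearization of \eqref{eq:CR} in $(\theta,u)$ defines a Fredholm operator
\[
\mathcal D\colon\R^L\oplus W^{1,4}(\mathcal E)\longrightarrow L^4(\Lambda^{0,1}\otimes\mathcal E),\qquad \mathcal E=u^*TX\bigl(-(k+1)P\bigr).
\]
We call a tame solution \emph{$k$-regular} if $\mathcal D$ is surjective.

\begin{lemma}\label{lem:regular}
Let $(\theta,u,E)$ be tame, and let $O\subset\bP^1\setminus P$ be open and nonempty.
\begin{enumerate}[(i)]
\item If the image of $\mathcal D$ contains all smooth forms with compact support in $O$, then the solution is $k$-regular.
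\item The solution becomes $k$-regular after adding to $\nu_\theta$ finitely many terms $w_j\nu^{(j)}$, where the $w_j$ are new real parameters and the $\nu^{(j)}$ are supported over compact subsets of $O$.
\item If the solution is $k$-regular, then the untwisted linearization is surjective, and its kernel maps onto the space of $k$-jets of holomorphic sections of $u^*TX$ at $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element annihilating the image of $\mathcal D$ solves the adjoint equation, which is of Cauchy--Riemann type. By unique continuation \cite[\S2.3]{McS}, it is zero if it vanishes on $O$. So forms supported in $O$ span the cokernel, which gives (i) and (ii).

In (iii), the image is closed and contains the dense set of smooth forms that vanish near $P$. To realize given jets, extend them to a smooth section that is holomorphic near $P$, and correct this section by a preimage under $\mathcal D$.
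\end{proof}

A \emph{$k$-regular family} is an open set $\cT$ of ideal solutions of some equation, all of which are $k$-regular and satisfy $\deg E\leq D$. Let $\cT_e\subset\cT$ be the subset where $E=e[0]$. By Lemmas \ref{lem:compact} and \ref{lem:regular}(iii) and the implicit function theorem, $\cT_e$ is a manifold, whose components may have different dimensions, and taking the jet of $u$ at $0$ is a submersion
\[
j_k\colon\cT_e\longrightarrow J_kX .
\]

\subsection{Drinfeld's model}

This subsection adapts the construction of \cite{Drinfeld} from formal arcs to holomorphic discs.

Give weight one to the coordinates of $\C^{N+1}$ and weight zero to those of $\C^r$. A \emph{presentation} consists of a coordinate $x_0$ of weight one, a splitting of the remaining coordinates into $\xi=(\xi_1,\dots,\xi_n)$ and $\eta=(\eta_1,\dots,\eta_{N+r-n})$, and a vector $F$ of $N+r-n$ weighted homogeneous polynomials that vanish on $X$. Put $B=\partial F/\partial\eta$, with adjugate $B^\sharp$. The determinant $\delta=\det B$ is homogeneous of some degree $d$. Let $d_i\in\{0,1\}$ be the weight of $\xi_i$.

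Near each point of $U=X\cap\{x_0\delta\ne0\}$, the variety $X$ is cut out by $F$, and the functions $\xi_i/x_0^{d_i}$ are local coordinates on it. We fix finitely many presentations whose open sets $U$ cover $X$.

Fix a presentation and integers $e\geq0$ and $K\geq2$. Consider tuples $y=(\gamma_0,R,\tilde\xi,\tilde\eta)$ of polynomials in $z$, where $\gamma_0$ and $R$ are monic of degrees $e$ and $ed$, and
\[
\deg\tilde\xi_i<\deg MR,\qquad \deg\tilde\eta_j<\deg M,\qquad\text{with } M\coloneqq(z\gamma_0R)^K.
\]
These tuples form an affine space. Write $\tilde\gamma=(\gamma_0,\tilde\xi,\tilde\eta)$, and let $Y$ be the closed algebraic subset defined by
\begin{equation}\label{eq:Y}
R\mid\delta(\tilde\gamma)\qquad\text{and}\qquad MR\mid B^\sharp(\tilde\gamma)F(\tilde\gamma).
\end{equation}

For a closed disc $\Delta$ centered at $0$, let $\mathscr O$ be the Banach algebra of continuous functions on $\Delta$ that are holomorphic in the interior. Let $\mathcal Q$ be the set of $\gamma=(\gamma_0,\xi,\eta)$, with $\gamma_0$ monic of degree $e$ and the other entries in $\mathscr O$, such that $F(\gamma)=0$. A germ $u^0\colon(\C,0)\to U$ has a unique lift $\gamma^0$ with first entry $z^e$, and $\delta(\gamma^0)$ is $z^{ed}$ times a unit. For small $\Delta$ and $\gamma\in\mathcal Q$ near $\gamma^0$, let $R$ be the monic polynomial with the same zero divisor as $\delta(\gamma)$ in $\Delta$. Division with remainder gives
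\begin{equation}\label{eq:division}
\xi=\tilde\xi+MR\,h,\qquad\eta=\tilde\eta+M\,l,
\end{equation}
and hence a tuple $y$. We mark the values at $\gamma^0$ by a superscript $0$.

\begin{lemma}\label{lem:Drinfeld}
If $\Delta$ is small enough, then $\gamma\mapsto(y,h)$ is a homeomorphism from a neighborhood of $\gamma^0$ in $\mathcal Q$ onto a neighborhood of $(y^0,h^0)$ in $Y\times\mathscr O^n$.
\end{lemma}

\begin{proof}
By Cauchy's formula, $R$ depends continuously on $\gamma$, and quotients and remainders depend holomorphically on the dividend and the divisor. For arbitrary $(y,h,l)$ near $(y^0,h^0,l^0)$, define $\gamma$ by \eqref{eq:division}. Since $R\mid M$, we have $\delta(\gamma)\equiv\delta(\tilde\gamma)$ modulo $R$. By Rouch\'e's theorem, $R$ and $\delta(\gamma)$ therefore have the same zero divisor if and only if $R\mid\delta(\tilde\gamma)$. In that case, Taylor expansion gives
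\[
B^\sharp(\tilde\gamma)F(\gamma)\equiv B^\sharp(\tilde\gamma)F(\tilde\gamma)+M\delta(\tilde\gamma)\,l\equiv B^\sharp(\tilde\gamma)F(\tilde\gamma)\pmod{MR}.
\]
In particular, $y\in Y$ whenever $y$ comes from $\gamma\in\mathcal Q$.

Let $G(y,h,l)$ be the quotient in the division of $B^\sharp(\tilde\gamma)F(\gamma)$ by $MR$. For $y\in Y$ the remainder is zero, and $\delta(\tilde\gamma)$ is not identically zero. So in this case $G=0$ if and only if $F(\gamma)=0$. The derivative of $G$ with respect to $l$ at the base point is multiplication by
\[
B^\sharp(\tilde\gamma^0)B(\gamma^0)/R^0\equiv\bigl(\delta(\tilde\gamma^0)/R^0\bigr)\operatorname{Id}\pmod{M^0/R^0}.
\]
This matrix is invertible at $z=0$, hence on $\Delta$ if $\Delta$ is small. By the implicit function theorem, $G=0$ determines $l$ as a continuous function of $(y,h)$.
\end{proof}

Let $E_y$ be the common zero divisor of the weight one entries of $\tilde\gamma$, and put $Y_{e'}=\{y\in Y\mid E_y=e'[0]\}$. Each $\gamma\in\mathcal Q$ near $\gamma^0$ defines a holomorphic disc in $X$, after removing the common zeros of its weight one entries. We record three properties.
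\begin{enumerate}[(a)]
\item The divisor of these common zeros is $E_y$, because $\gamma_0\mid M$.
\item If $y\in Y_{e'}$ and $K>k+e$, the discs defined by $\gamma$ and $\tilde\gamma$ have the same $k$-jet at $0$, because $z^K\mid M$. This jet is an algebraic function of $y\in Y_{e'}$.
\item For $\ell\geq\deg MR$, the assignment $u^0\mapsto y^0$ is a morphism $\iota\colon J_\ell U\to Y_e$, which is locally a linear projection onto $Y_e$.
\end{enumerate}
To see (c), note that the $\gamma$ with $y\in Y_e$ are the lifts with first entry $z^e$ of the discs near $u^0$. These discs are parametrized by their coordinates $\xi_i/x_0^{d_i}$. By Lemma~\ref{lem:Drinfeld}, the coefficients of the polynomials $\tilde\xi_i/z^{ed_i}$ are then local coordinates on $Y_e$, and $\iota$ truncates Taylor series.

\subsection{Charts}

\begin{proposition}\label{prop:charts}
For every $k$ there is a $k'\geq k$ with the following property. Let $(\theta^0,u^0,E^0)$ be a $k'$-regular ideal solution with $\deg E^0\le D$. For each $a\in P$, choose one of the fixed presentations containing $u^0(a)$, and let $Y^a$ be its model with $e=\operatorname{mult}_aE^0$ and $K=k+D+2$, in a coordinate centered at $a$. Then a neighborhood of $(\theta^0,u^0,E^0)$ is a $k$-regular family, and it is homeomorphic to an open subset of
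\[
\prod_{a\in P}Y^a\times\R^q
\]
for some $q$. The component $y_a\in Y^a$ is the tuple attached by Lemma \ref{lem:Drinfeld} to the restriction of $(u,E)$ to a small disc around $a$.
\end{proposition}

\begin{proof}
Take $k'$ larger than $\deg MR$ for all the finitely many models that can occur. Choose small disjoint discs $\Delta_a$ on which $\nu_\theta$ vanishes for $\theta$ near $\theta^0$, and to which Lemma \ref{lem:Drinfeld} applies. We often omit the index $a$.

\medskip
\textbf{Step 1.} \emph{Restriction to the discs.}
For $(\theta,u,E)$ near the given solution, the divisor $E+u^*(x_0=0)$ on $\Delta$ is supported near the center, by Lemma \ref{lem:compact}. Its degree is $e$ by the Poincar\'e--Lelong formula, because $\mu(\Delta)$ and the restriction of $u$ to a neighborhood of $\partial\Delta$ are close to their values at the given solution. Let $\gamma_0$ be the monic polynomial with this divisor, and let $\gamma$ be the lift of $u$ with first entry $\gamma_0$. Then $\gamma\in\mathcal Q$, and $\gamma$ is close to $\gamma^0$ by the maximum principle.

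Conversely, $\gamma$ determines $(u,E)$ on $\Delta$. The measure $\mu$ is $dd^c$ of the logarithm of the norm of the weight one entries of $\gamma$, so it depends continuously on $\gamma$.

\medskip
\textbf{Step 2.} \emph{The product structure.}
Write $\xi(u)$ for the vector of local coordinates $(\xi_i/x_0^{d_i})\circ u$. By \eqref{eq:division}, we have componentwise
\[
\xi(u)=\rho_y+Q_yh,\qquad\text{where}\quad\rho_{y,i}=\tilde\xi_i/\gamma_0^{d_i}\quad\text{and}\quad Q_{y,i}=MR/\gamma_0^{d_i}.
\]
Here $\rho_y$ is a rational function with poles near the center, while $Q_y$ and $\rho_{y^0}$ are polynomials. Let $\beta$ be a cutoff function that equals $1$ on $\frac12\Delta$ and vanishes near $\partial\Delta$. Define $v\colon\bP^1\to X$ by $v=u$ outside the discs and by
\begin{equation}\label{eq:v}
\xi(v)=\xi(u)-\beta\,(\rho_y-\rho_{y^0})
\end{equation}
on each disc. On $\frac12\Delta$ this reads $\xi(v)=\rho_{y^0}+Q_yh$. Hence $v$ is smooth and $C^1$-close to $u^0$. It satisfies
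\begin{equation}\label{eq:aux}
\begin{gathered}
\dbar v=\nu_\theta(z,v)-\sum_{a\in P}\dbar\beta_a\,(\rho_{y_a}-\rho_{y_a^0})\cdot\partial_\xi,\\
Q_{y_a,i}\ \text{ divides }\ \xi_i(v)-\rho_{y_a^0,i}\ \text{ on }\tfrac12\Delta_a\quad\text{for all $a$ and $i$}.
\end{gathered}
\end{equation}

Conversely, let $(y,\theta,v)$ be a solution of \eqref{eq:aux} near $(y^0,\theta^0,u^0)$, with $y\in\prod Y^a$. On $\Delta$, the function $\xi(v)+\beta(\rho_y-\rho_{y^0})$ is meromorphic and of the form $\rho_y+Q_yh$, with $h\in\mathscr O^n$ near $h^0$. Lemma \ref{lem:Drinfeld} produces $\gamma$. The disc defined by $\gamma$ agrees with $v$ near $\partial\Delta$, since both have the same coordinates there. So we obtain an ideal solution. The two constructions are continuous and inverse to each other.

Now \eqref{eq:aux} makes sense for all $y$ near $y^0$ in the ambient affine space. Expressing the remainders by Cauchy integrals, we view it as the vanishing of a smooth map of $(y,\theta,v)$, with $v$ of class $W^{1,4}$. At $y=y^0$, it consists of \eqref{eq:CR} together with conditions on jets of order at most $k'$ at $P$. By Lemma \ref{lem:regular}(iii), its derivative in $(\theta,v)$ is surjective with finite-dimensional kernel. The implicit function theorem shows that the solution space is locally a product of the $y$-space with $\R^q$. Restricting $y$ to $\prod Y^a$ gives the chart.

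\medskip
\textbf{Step 3.} \emph{Regularity of nearby points.}
The derivative in $(\theta,v)$ remains surjective at nearby solutions. So, for any smooth form $\alpha$ supported outside the discs, there is a solution $(\dot\theta,\dot v)$ of the linearized equation with right-hand side $\alpha$, such that $\dot v$ has coordinates $Q_y\dot h$ on each disc with $\dot h$ holomorphic. The corresponding variation of $\gamma$ is
\[
\bigl(0,\ MR\,\dot h,\ -B(\gamma)^{-1}\,\tfrac{\partial F}{\partial\xi}(\gamma)\,MR\,\dot h\bigr).
\]
It is holomorphic and divisible by $M$, because $\delta(\gamma)$ is $R$ times a unit. Hence it defines a holomorphic section of $u^*TX$ over $\Delta$, which vanishes to order at least $K-D>k$ at the zeros of $z\gamma_0$. These zeros include the points of $\supp E\cup\{0\}$ in $\Delta$. This section glues with $\dot v$, and so $\alpha$ lies in the image of $\mathcal D$ at $(\theta,u,E)$. Lemma~\ref{lem:regular}(i) gives $k$-regularity.
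\end{proof}

\begin{corollary}\label{cor:occurs}
Let $e\leq D$ and $k\geq0$. Every jet in $X$, of any order, is the jet at $0$ of a point of $\cT_e$ for some $k$-regular family $\cT$.
\end{corollary}

\begin{proof}
Extend the jet to a smooth map $u\colon\bP^1\to X$ that is holomorphic near $0$. Choose $\nu$, vanishing for $z$ near $0$, with $\nu(z,u(z))=\dbar u$. Then apply Lemma \ref{lem:regular}(ii) and Proposition \ref{prop:charts} to $(u,e[0])$.
\end{proof}

\section{Purity of the discriminant}\label{sec:purity}

In this section we prove Theorem \ref{thm:purity}. All chains and homology groups have coefficients in $\F_2$.

\subsection{Preliminaries}

A semialgebraic $j$-chain is a closed semialgebraic set of pure dimension $j$. The sum of two $j$-chains is the closure of their symmetric difference. The boundary of a chain is the closure of the set of points near which it is homeomorphic to an odd number of half-spaces glued along their boundaries. These chains compute Borel--Moore homology; see \cite[Appendix]{MP}. Complex varieties are cycles, since their singular loci have real codimension at least two.

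We allow finite formal sums of chains of different dimensions. For a semialgebraic set $Z$, we put
\[
\langle Z\rangle\coloneqq\sum_j\overline{\{z\in Z\mid Z\text{ has dimension $j$ at }z\}}.
\]
This construction is compatible with products.

All these notions are local and topological. They therefore apply to any finite collection of subsets of a space $\cT$ that are simultaneously semialgebraic in a chart around each point. A $j$-cycle in this sense has a class in $H_j^{BM}(\cT)$, because top-degree Borel--Moore homology is a sheaf on its support. The class is additive. It vanishes for a boundary $\partial C$, by the exact sequence of the pair $(C,\partial C)$.

For a compact semialgebraic set $\Sigma\subset\C^r$, let $\cC(\Sigma)$ be the direct limit over $k$, under taking preimages, of the groups of chains in $J_kX|_{p^{-1}(\Sigma)}$. If $V\subset J_kX$ is a chain of pure dimension and $\cT$ is a $k$-regular family, we define
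\[
[V]_e\coloneqq\bigl\langle j_k^{-1}(V)\bigr\rangle,\qquad\text{where } j_k\colon\cT_e\to J_kX,
\]
with closures taken in $\cT$. Since $j_k$ is a submersion, this is additive in $V$ and extends to $\cC(\Sigma)$.

We say that a statement holds in \emph{sufficiently regular families} if there is a $k$ such that it holds in all $k$-regular families. For sufficiently regular families, Proposition \ref{prop:charts} and properties (a) and (b) give, in the chart around any point,
\begin{equation}\label{eq:chain}
[V]_e=\bigl\langle Y^0_e(V)\bigr\rangle\times\prod_{a\in P\setminus\{0\}}\bigl\langle Y^a_0\bigr\rangle\times\R^q .
\end{equation}
Here $Y^0_e(V)\subset Y^0_e$ is the semialgebraic set of tuples whose jet lies in $V$, and $Y^a_0\subset Y^a$ is the Zariski open set where $E_y=0$. In particular, any finitely many of the chains $[V]_e$ are simultaneously semialgebraic in charts.

We will use the following implication:
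\begin{equation}\label{eq:injective}
\sum_{e=0}^D[V_e]_e=0\ \text{ in sufficiently regular families}\quad\Longrightarrow\quad V_0=\dots=V_D=0.
\end{equation}
Indeed, let $e$ be minimal with $V_e\neq0$. By Corollary \ref{cor:occurs}, there is a point of some $\cT_e$ whose jet lies in $V_e$. Near this point the terms with larger index are empty, by semicontinuity, while $[V_e]_e\ne0$.

\subsection{The boundary formula}

The next proposition says that bubbling away from $0$ creates no boundary, and that the boundary created at $0$ is again given by conditions on jets.

\begin{proposition}\label{prop:boundary}
For $V\in\cC(\Sigma)$ and $e\leq D$, there are chains $\partial_{e',e}V\in\cC(\Sigma)$, for $e<e'\leq D$, such that
\[
\partial[V]_e=[\partial V]_e+\sum_{e'>e}[\partial_{e',e}V]_{e'}
\]
in sufficiently regular families. If $V$ is a complex algebraic subvariety of $J_kX$, then $[V]_e$ is a cycle.
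\end{proposition}

\begin{proof}
We may assume that $V$ has pure dimension. The factors $\langle Y_0^a\rangle$ in \eqref{eq:chain} are sums of complex varieties, hence cycles. Thus
\begin{equation}\label{eq:boundary}
\partial[V]_e=\partial\bigl\langle Y^0_e(V)\bigr\rangle\times\prod_{a\in P\setminus\{0\}}\bigl\langle Y^a_0\bigr\rangle\times\R^q .
\end{equation}
If $V$ is complex algebraic, then $Y^0_e(V)$ is constructible and the right-hand side is zero. This proves the last assertion.

In general, let $C$ be the part of $\partial[V]_e$ of some fixed dimension. By semicontinuity, the multiplicity of $E$ at $0$ is locally constant on a dense open subset of $C$. Take a chart centered at a point of this subset, and let $e'\geq e$ be the multiplicity there. Nearby points of $C$ have $E=e'[0]$ on the disc around $0$. By \eqref{eq:boundary}, a dense open set of them has $E=0$ on the other discs. Hence $C$ is the closure of a union of relatively open pieces, each contained in some $\cT_{e'}$. It remains to identify these pieces.

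Near a point of $\cT_e$, the chain $[V]_e$ lies in $\cT_e$ and is the preimage of $V$ under a submersion. So the pieces in $\cT_e$ make up $[\partial V]_e$.

Let $e'>e$, and fix a presentation with open set $U$. Around every point of $\cT_{e'}$ with $u(0)\in U$, there is a chart $Y\times\R^q$ with one and the same model $Y$, of degree $e'$. In it, $\cT_{e'}$ corresponds to $Y_{e'}\times\R^q$, and the projection to $Y_{e'}$ is $\iota\circ j_\ell$. We may use the same $\ell$ for all presentations. Triangulate the chain $\partial\langle Y_e(V)\rangle$ compatibly with $Y_{e'}$, and keep those of its simplices that lie in $Y_{e'}$. By property (c), their preimage under $\iota$ is a semialgebraic chain $V_U$ in $J_\ell U$. It does not depend on $\cT$. By \eqref{eq:boundary}, the pieces of $\partial[V]_e$ in $\cT_{e'}\cap\{u(0)\in U\}$ make up $j_\ell^{-1}(V_U)$.

As $j_\ell$ is a submersion and every jet occurs (Corollary \ref{cor:occurs}), the chains $V_U$ for different presentations agree on overlaps. They glue to a semialgebraic chain $\partial_{e',e}V$ in $J_\ell X$, for which the stated formula holds. This chain lies over $\Sigma$, because $p(u(0))$ is continuous on $\cT$ and takes values in $\Sigma$ on $[V]_e$.
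\end{proof}

We regard a point $x\in X=J_0X$ as a chain. By Proposition \ref{prop:boundary}, $[x]_0$ is a cycle.

\begin{corollary}\label{cor:move}
Let $b\in\Sigma$ satisfy $H_*(p^{-1}(\Sigma),p^{-1}(b))=0$, and let $x\in p^{-1}(\Sigma)$. Then there are a point $x'\in p^{-1}(b)$ and chains $V_1,\dots,V_D\in\cC(\{b\})$ and $C_0,\dots,C_D\in\cC(\Sigma)$ such that, in sufficiently regular families,
\[
[x]_0+\partial\sum_{e=0}^D[C_e]_e=[x']_0+\sum_{e=1}^D[V_e]_e .
\]
\end{corollary}

\begin{proof}
Let $C_0$ be a semialgebraic arc in $p^{-1}(\Sigma)$ from $x$ to a point $x'\in p^{-1}(b)$. Assume that $C_0,\dots,C_{e-1}$ have been chosen such that
\[
[x]_0+\partial\sum_{i<e}[C_i]_i=\sum_{i=0}^D[V_i]_i,
\]
where $V_0=x'$, all $V_i$ lie in $\cC(\Sigma)$, and $V_i\in\cC(\{b\})$ for $i<e$. For $e=1$, this holds by Proposition \ref{prop:boundary}. The left-hand side is a cycle. So Proposition \ref{prop:boundary} and \eqref{eq:injective} give
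\[
\partial V_e=\sum_{i<e}\partial_{e,i}V_i\in\cC(\{b\}).
\]
The map $J_kX\to X$ is a locally trivial bundle with fiber $\C^{nk}$. By the Thom isomorphism, the Borel--Moore homology of the pair $(J_kX|_{p^{-1}(\Sigma)},J_kX|_{p^{-1}(b)})$ vanishes. Hence there is a $C_e\in\cC(\Sigma)$ with $V_e+\partial C_e\in\cC(\{b\})$. Adding $\partial[C_e]_e$ does not change the terms with index less than $e$, so the induction continues.
\end{proof}

\subsection{Construction of the equation}\label{sec:equation}

Let $f$ and $s$ be as in Theorem \ref{thm:purity}, and suppose that $x\in f^{-1}(s)$ is a critical point. We may assume that $S\subset\C^r$ is affine and closed, that $X\subset\bP^N\times\C^r$ is closed, and that $f=p$.

Put $m=\dim S\geq2$. Choose holomorphic coordinates $t_1,\dots,t_m$ centered at $s$ such that
\begin{equation}\label{eq:direction}
\partial/\partial t_1\notin\im(df_x),
\end{equation}
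and such that the plane $\Pi=\{t_3=\dots=t_m=0\}$ meets $\Disc(f)$ only at the origin. This is possible because $\Disc(f)$ has codimension at least two. After rescaling, the chart contains the closed ball of radius $3$. We identify this ball with its preimage in $S$.

\medskip
\textbf{A convex set of spheres.}
Let $\chi\colon\bP^1\to[0,1]$ be smooth, with $\chi=1$ for $|z|\leq\frac12$ and $\chi=0$ for $|z|\geq1$. Define
\[
g_0\colon\bP^1\longrightarrow\Pi_+\coloneqq\{t\in\Pi\mid t_2\in\R_{\geq0}\},\qquad g_0(z)=\bigl(\chi(z)z,\,1-\chi(z)\bigr).
\]
Then $|g_0|\leq1$ everywhere, and $|g_0|\geq\frac15$ for $|z|\geq\frac14$. Let $\mathcal G$ be the convex set of smooth maps $g\colon\bP^1\to\Pi_+$ such that
\[
g=g_0\ \text{ for }|z|\leq\tfrac14,\qquad|g-g_0|\leq\tfrac1{10},\qquad|dg|\leq c_0 .
\]
For a suitable constant $c_0$, every finite subset of $\bP^1$ has a neighborhood on which some $g\in\mathcal G$ is holomorphic. Indeed, around each point $a$ of the subset with $|a|\geq\frac12$, interpolate between $g_0$ and the constant $g_0(a)$ on a small disc. The derivative is bounded independently of the radius of the disc.

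For $|z|\geq\frac14$, every $g\in\mathcal G$ takes values in the compact set $\Gamma=\{t\in\Pi_+\mid\frac1{10}\leq|t|\leq2\}$, which misses $\Disc(f)$. Choose $0<\varepsilon<\frac12$ such that $c+\Gamma$ misses $\Disc(f)$ for $|c|\leq\varepsilon$. Let $\Sigma\subset\{|c|<\varepsilon\}$ be a compact, contractible, semialgebraic neighborhood of $s$ in $S$, over which the sheaves $R^if_*\F_2$ are constant. Pick $b=(0,b_2,0,\dots,0)\in\Sigma$ with $b_2>0$. By the Leray spectral sequence,
\begin{equation}\label{eq:acyclic}
H_*\bigl(f^{-1}(\Sigma),f^{-1}(b)\bigr)=0 .
\end{equation}

The compact set $b+[0,1]\cdot\Gamma$ lies in $\Pi\setminus\{0\}$, so it misses $\Disc(f)$. Hence there is a smooth function $\sigma\colon\C^m\to[0,1]$, equal to $0$ near $b$ and to $1$ outside a small neighborhood of $b$, such that $\sigma(0)=1$ and the compact set
\[
\Gamma'=\{c+\sigma(c)t\mid|c|\leq\varepsilon,\ t\in\Gamma\}
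\]
misses $\Disc(f)$. Choose complex linear maps $H_y\colon\C^m\to T_yX$, smooth in $y\in X$ and compactly supported, with $df_y\circ H_y=\operatorname{id}$ for $y$ near $f^{-1}(\Gamma')$. We will study the equations
\[
\dbar u=\sigma(c)\,H_u(\dbar g),\qquad g\in\mathcal G .
\]

\medskip
\textbf{Keeping the solutions tame.}
We let $g$ depend on the solution, in such a way that it is holomorphic wherever bubbling occurs.

The right-hand sides above are uniformly bounded. By \eqref{eq:lower}, there is a constant $c_1$ such that every ideal solution of total mass zero has its measure in the weakly compact, metrizable set
\[
\mathcal K=\{\mu\mid\mu(\bP^1)=0,\ \mu\geq-c_1\,dA\}.
\]
In particular, $\deg E$ is bounded for these solutions. From now on, $D$ is such a bound.

Each $\mu\in\mathcal K$ has finitely many atoms of mass at least one, so some $g\in\mathcal G$ is holomorphic near all of them. For fixed $g$, the set of $\mu\in\mathcal K$ with no such atom on $\supp\dbar g$ is open. By compactness, finitely many of these open sets $\mathcal K_1,\dots,\mathcal K_J$, belonging to $g_1,\dots,g_J\in\mathcal G$, cover $\mathcal K$.

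Smooth test functions separate the points of $\mathcal K$. By the Lebesgue number lemma, integration against finitely many of them gives a linear map $\mom$ to some $\R^I$ such that each fiber of $\mom|_{\mathcal K}$ lies in some $\mathcal K_j$. Thus the open sets $\R^I\setminus\mom(\mathcal K\setminus\mathcal K_j)$ cover $\R^I$. Let $\{\lambda_j\}$ be a subordinate smooth partition of unity. We put
\begin{equation}\label{eq:equation}
g_\tau=\sum_j\lambda_j(\tau)g_j\in\mathcal G,\qquad\nu_{(c,\tau)}(z,y)=\sigma(c)\,H_y\bigl(\dbar g_\tau(z)\bigr),
\end{equation}
for $|c|<\varepsilon$ and $\tau\in\R^I$. Let $\cM$ be the set of ideal solutions $(c,\tau,u,E)$ of this equation with
\[
c\in\Sigma,\qquad f\circ u=c+\sigma(c)g_\tau,\qquad\mu(\bP^1)=0,\qquad\tau=\mom(\mu).
\]
By Lemma \ref{lem:compact}, $\cM$ is compact. By construction, at each point of $\cM$ and for each $j$,
\begin{equation}\label{eq:tame}
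\text{either $\lambda_j$ vanishes near $\tau$, or $\supp\dbar g_j$ is disjoint from $\supp E\cup\{0\}$.}
\end{equation}
So all points of $\cM$ are tame.

\begin{lemma}\label{lem:thicken}
For every $k$, one can add to \eqref{eq:equation} finitely many terms, linear in new parameters $w$, such that $\cM\subset\{w=0\}$ has a neighborhood $\cT$ that is a $k$-regular family.
\end{lemma}

\begin{proof}
Let $k'$ be attached to $k$, and $k''$ to $k'$, by Proposition \ref{prop:charts}. At a given point of $\cM$, choose $j$ with $\lambda_j(\tau)>0$. The map $g_j$ is not constant, so the open set where $\dbar g_j\ne0$ is nonempty. By Lemma \ref{lem:regular}(ii), the point becomes $k''$-regular after adding finitely many terms $w_i\lambda_j(\tau)\nu^{(i)}$, with $\nu^{(i)}$ supported over this open set. By \eqref{eq:tame}, such terms keep all points of $\cM$ tame.

A neighborhood of the given point in $\cM$ is now $k'$-regular, and it stays so when further terms of this kind are added. By compactness, finitely many terms make all of $\cM$ $k'$-regular. We conclude by Proposition \ref{prop:charts}.
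\end{proof}

\subsection{Proof of Theorem \ref{thm:purity}}

\begin{proof}[Proof of Theorem \ref{thm:purity}]
We keep the notation of Section \ref{sec:equation} and derive a contradiction. By \eqref{eq:acyclic}, Corollary \ref{cor:move} applies to the critical point $x$. Choose $\cT$ as in Lemma \ref{lem:thicken}, regular enough for the conclusion of that corollary and covered by finitely many charts. The cycles
\[
[x]_0\qquad\text{and}\qquad\zeta\coloneqq[x']_0+\sum_{e\geq1}[V_e]_e
\]
are then homologous in the closed subset $\cT_\Sigma=\{f(u(0))\in\Sigma\}$ of $\cT$.

After shrinking $\cT$, we may assume that $\mu(\bP^1)=0$ on $\cT$, that $f\circ u$ takes values in the coordinate ball, and that $df\circ H=\operatorname{id}$ at $u(z)$ for $|z|\geq\frac14$. Let $\R^L$ be the vector space of the parameters $(c,\tau,w)$, and consider the continuous map
\[
\Phi\colon\cT_\Sigma\longrightarrow\R^L,\qquad\Phi=\bigl(f(u(0))-c,\ \mom(\mu)-\tau,\ w\bigr).
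\]
At a zero of $\Phi$, the map $f\circ u-c-\sigma(c)g_\tau\colon\bP^1\to\C^m$ is holomorphic and vanishes at $0$, hence vanishes identically. Therefore $\Phi^{-1}(0)=\cM$.

As $\cM$ is compact, the generator of $H^L(\R^L,\R^L\setminus\{0\})$ pulls back to a class in $H^L_c(\cT_\Sigma)$. Pairing it with the $L$-dimensional part of a cycle gives a number $\#(\cdot)\in\F_2$. This number depends only on the homology class, and it is zero for cycles disjoint from $\cM$.

\medskip
\textbf{Claim 1.} $\#([x]_0)=0$.

If $E=0$ and $u(0)=x$, then $f(u(0))=0$ and $(f\circ u)'(0)\in\im(df_x)$. The last two conditions are closed on $\cT$, because the maps $f\circ u$ converge uniformly and are holomorphic near $0$. So they hold on all of $[x]_0$. At a point of $\cM$ with $f(u(0))=0$, we have $c=0$ and $f\circ u=g_\tau$, and hence $(f\circ u)'(0)=\partial/\partial t_1$. By \eqref{eq:direction}, $[x]_0$ is disjoint from $\cM$.

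\medskip
\textbf{Claim 2.} $\#(\zeta)=1$.

On $\zeta$ we have $f(u(0))=b$. At a point of $\cM$ with $c=b$, the map $u$ is holomorphic, since $\sigma(b)=0$. Then $\mu$ is a nonnegative measure of total mass zero. So $u$ is constant, $E=0$ and $\tau=0$. The chains $[V_e]_e$ with $e\geq1$ lie in the closed set where $E\ne0$. Thus $\zeta$ meets $\cM$ in exactly one point, the constant map to $x'$, and near this point $\zeta=\{u(0)=x'\}\subset\cT_0$.

The linearization in $u$ at this point is $\dbar$ on a trivial bundle, which is an isomorphism on the sections that vanish at $0$. Hence $\zeta$ is locally a manifold with coordinates $(c,\tau,w)$. For $w=0$ and $c$ near $b$, the equation is $\dbar u=0$, so the solution is the constant map and $\Phi=(b-c,-\tau,0)$. Since the last component of $\Phi$ is $w$, the restriction of $\Phi$ to $\zeta$ is a local diffeomorphism at this point. This proves the claim.

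\medskip
Since $[x]_0$ and $\zeta$ are homologous, the two claims contradict each other. Hence $f$ has no critical point over $s$.
\end{proof}

\section*{AI disclosure}
This paper, including its proofs, was written by an AI system, with \cite{CKSW} as the starting point.

\end{document}
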